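\documentclass[a4paper]{amsart}

\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Lagrangian Lens Spaces in Quintic Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quintic threefolds, Lagrangian rational homology spheres, K3 surfaces}

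\begin{document}

\begin{abstract}
We prove that a smooth quintic threefold, with its Fubini--Study form, contains infinitely many pairwise disjoint Lagrangian rational homology spheres. There is one for each reduced fraction $a/n$ between $0$ and $1$, and it is diffeomorphic to the lens space $L(n,1)$. The proof uses an open subset of the quintic with a free Hamiltonian circle action whose reduced spaces are K3 surfaces. We classify the levels and the diffeomorphism types of the invariant Lagrangian rational homology spheres in this subset. The same result holds for every Calabi--Yau complete intersection threefold in projective space. We also obtain infinite disjoint collections from Tyurin degenerations.
\end{abstract}

\maketitle

\section{Introduction}

In 1983 Alexander Varchenko proved that a nodal quintic threefold in $\pp^4$ has at most $135$ nodes \cite{Var83}. Ten years later Duco van Straten found one with $130$ \cite{vS93}. When the nodes are smoothed, each of them is replaced by a three-dimensional sphere, its vanishing cycle. These spheres are Lagrangian for the Fubini--Study form \cite{Don00}, and they are pairwise disjoint. Since all smooth quintics are symplectomorphic, each of them contains $130$ disjoint Lagrangian spheres.

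Varchenko's bound says nothing about Lagrangians that do not come from a common degeneration. The problem of how large a disjoint collection can be arises from the work of Smith, Thomas and Yau \cite{STY02,ST03}, who used such collections to perform symplectic surgeries. On a complex surface there is an easy bound: a Lagrangian sphere has self-intersection $-2$, so disjoint ones are independent in homology. On a threefold the intersection form is skew-symmetric and this argument fails. The analogy with complex curves suggests that there may be no bound at all. Clemens constructed infinitely many rigid rational curves on a very general quintic \cite{Cle83}, and arbitrarily many of them can be chosen disjoint \cite{Fri91}.

In this analogy the counterparts of rigid curves are the Lagrangian \emph{rational homology spheres}. They are the objects of Joyce's proposed count of special Lagrangians \cite{Joy02}. Unlike a torus, such a Lagrangian cannot be pushed off itself by a small Lagrangian deformation, because every closed one-form on it has a zero. Mak and Ruddat \cite{MR20} constructed Lagrangian rational homology spheres in Calabi--Yau threefolds from tropical curves, and they found more than $300$ disjoint ones in the mirror quintic. For the quintic itself, the largest disjoint collection that we know from the literature is the one given by van Straten's nodes. We show that the number is infinite.

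\begin{theorem}\label{thm:main}
Let $X$ be a smooth quintic threefold, or any smooth Calabi--Yau complete intersection threefold in projective space, equipped with the Fubini--Study form. There are embedded Lagrangian submanifolds $L_h\subset X$, indexed by the rational numbers $h\in(0,1)$, with the following properties:
\begin{itemize}
\item they are pairwise disjoint,
\item if $h=a/n$ in lowest terms, then $L_h$ is diffeomorphic to the lens space $L(n,1)$,
\item the class of each $L_h$ in $H_3(X,\qq)$ is non-zero.
\end{itemize}
\end{theorem}

In particular, one quintic contains all the lens spaces $L(n,1)$ with $n\geq 2$ at the same time. No genericity is required of the symplectic form, whose class generates $H^2(X,\zz)\cong\zz$. None of the $L_h$ is simply connected. Thus we settle the finiteness problem for rational homology spheres, but not for spheres.

The proof starts from a quintic form of degree three in $x_0,x_1,x_2$ and degree two in $y_0,y_1$. Its zero set is singular along a line and a plane. The rest is a $\cc^*$-bundle over a K3 surface $Z\subset\pp^2\times\pp^1$, and it embeds symplectically into every smooth quintic. Symplectic reduction by the unit circle gives a segment of K\"ahler classes on $Z$. Whenever the segment crosses the hyperplane orthogonal to a class of square $-2$, the surface acquires a Lagrangian sphere, and the circle bundle over this sphere is a lens space. The K3 lattice is large enough that such a crossing occurs at every rational point of the segment. Different points give different levels of the moment map, so disjointness is automatic.

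The individual tools are known. Lagrangians obtained as circle bundles appear in the work of Audin, Lalonde and Polterovich \cite{ALP94} and of Biran and Cieliebak \cite{BC01}. Turning holomorphic curves on a K3 surface into Lagrangians by a change of complex structure goes back to Harvey and Lawson \cite{HL82}. Transporting the symmetries of a singular fibre to a smooth one is a method of Ruan \cite{Rua01}, developed in general by Harada and Kaveh \cite{HK15}. What we add is the use of the dense set of crossings, together with a degeneration of the quintic in which the reduced K\"ahler classes are not proportional to one another.

Finally, the construction is not restricted to complete intersections. In Section~\ref{sec:tyurin} we apply it to threefolds that degenerate to two components meeting along a K3 surface, as studied by Tyurin \cite{Tyu04}.

\section{K3 surfaces and lens spaces}\label{sec:basics}

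This section collects our conventions and the standard results that we use. General references are \cite{BHPV04,Huy16} for K3 surfaces and \cite{MS17} for symplectic geometry.

Lagrangian submanifolds are closed, connected and embedded. A \emph{rational homology sphere} is a closed connected orientable three-manifold with $b_1=0$. The \emph{lens space} $L(m,1)$ is the quotient of $S^3\subset\cc^2$ by the scalar action of the $m$-th roots of unity. A principal circle bundle over $S^2$ with Chern number $k$ has total space $L(|k|,1)$ if $k\neq0$, and $S^1\times S^2$ if $k=0$.

The circle is $S^1=\rr/\zz$. We normalize the Fubini--Study form on $\pp^N$ so that lines have area one. Its pull-back to the unit sphere of $\cc^{N+1}$ is then the restriction of $\frac{i}{2\pi}\sum dz_j\wedge d\bar z_j$. By Moser's theorem, two symplectic forms on a closed manifold that are joined by a path of cohomologous symplectic forms are related by a diffeomorphism isotopic to the identity.

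A \emph{K3 surface} is a compact simply connected complex surface $Z$ with a nowhere vanishing holomorphic two-form $\Omega_Z$. We identify homology and cohomology of $Z$ by Poincar\'e duality. The lattice $\Lambda=H^2(Z,\zz)$ is even and unimodular, and
\[
\Lambda\;\cong\;U^{\oplus3}\oplus E_8(-1)^{\oplus 2}.
\]
Here $U$ has a basis $u,u'$ with $u^2=u'^2=0$ and $u\cdot u'=1$. A \emph{root} is a class $\sigma\in\Lambda$ with $\sigma^2=-2$. A sublattice $M\subset\Lambda$ is \emph{primitive} if $\Lambda/M$ is torsion-free. The classes of $\re\Omega_Z$ and $\im\Omega_Z$ span an oriented positive definite plane in $\Lambda_\rr$, the \emph{period plane}. A real class has type $(1,1)$ if and only if it is orthogonal to this plane, and the Picard group of $Z$ is the group of integral classes of type $(1,1)$. We need four further facts.

\begin{enumerate}[(F1)]
\item Any two primitive embeddings of an even lattice of rank two into $\Lambda$ differ by an isometry of $\Lambda$ \cite[Theorem I.2.9]{BHPV04}.
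\item (Local Torelli theorem.) Let $P_0$ be the period plane of $Z$. There is a smooth family of K3 complex structures $J_P$ on the underlying manifold, parametrized by the oriented planes $P\subset\Lambda_\rr$ near $P_0$, such that $J_{P_0}$ is the given structure and $J_P$ has period plane $P$ \cite[Chapter 6]{Huy16}.
\item Every K\"ahler form for $J_{P_0}$ extends to a smooth family of K\"ahler forms for the structures $J_P$, with $P$ near $P_0$ \cite{KS60}.
\item Every K\"ahler class on a K3 surface contains a Ricci-flat K\"ahler form $\eta$ \cite{Yau78}. The holomorphic two-form can then be scaled, with any prescribed phase, so that $\Omega\wedge\overline\Omega=2\eta^2$. For this scaling there is another K3 complex structure on the same oriented manifold for which $\re\Omega$ is a K\"ahler form and $\im\Omega+i\eta$ is a holomorphic two-form \cite[Chapter 7]{Huy16}.
\end{enumerate}

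\section{Necks and their invariant Lagrangians}\label{sec:necks}

All our Lagrangians will be found inside open symplectic manifolds of one kind, which we describe without reference to a projective threefold.

\begin{definition}\label{def:neck}
Let $Z$ be a K3 surface and $I\subset\rr$ an open interval. A \emph{neck over $Z\times I$} is a principal circle bundle $(\pi,\mu)\colon W\to Z\times I$ with a symplectic form $\omega$ on $W$ such that:
\begin{enumerate}[(a)]
\item the vector field $V$ generating the circle action satisfies $\iota_V\omega=-d\mu$;
\item for each $h\in I$, the restriction of $\omega$ to the \emph{level} $W_h=\mu^{-1}(h)$ equals $\pi^*\eta_h$, where $\eta_h$ is a K\"ahler form on $Z$;
\item if $e\in H^2(Z,\zz)$ is the Chern class of the bundle, then there is a class $\kappa\in H^2(Z,\zz)$ with
\begin{equation}\label{eq:DH}
[\eta_h]=\kappa-he\qquad\text{for all }h\in I.
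\end{equation}
\end{enumerate}
The neck is \emph{skew} if $\kappa$ and $e$ are linearly independent. It is \emph{primitive} if, in addition, they generate a primitive sublattice.
\end{definition}

The linear variation in \eqref{eq:DH} is an instance of the Duistermaat--Heckman theorem \cite{DH82}. We will check it directly in our examples.

The level $W_h$ is a circle bundle over $Z$ with Chern class $e$. If $S\subset Z$ is Lagrangian for $\eta_h$, then by condition (b) the three-manifold
\[
L(S,h)=W_h\cap\pi^{-1}(S)
\]
is Lagrangian in $W$. We call a Lagrangian \emph{invariant} if the circle action preserves it.

\begin{lemma}\label{lem:invariant}
Every invariant Lagrangian in a neck has the form $L(S,h)$. It is a rational homology sphere if and only if $S$ is a sphere and $e\cdot[S]\neq0$. In this case it is diffeomorphic to $L(m,1)$, where $m=|e\cdot[S]|$, and
\begin{equation}\label{eq:level}
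h=\frac{\kappa\cdot[S]}{e\cdot[S]}.
\end{equation}
\end{lemma}

\begin{proof}
Let $L$ be an invariant Lagrangian. Since $V$ is tangent to $L$, the form $d\mu=-\iota_V\omega$ vanishes on $L$. Hence $L$ lies in one level $W_h$. The quotient $S=L/S^1$ is an embedded surface in $Z$, and it is Lagrangian for $\eta_h$ by condition (b).

Suppose that $L$ is a rational homology sphere. Then $S$ is orientable, because $L$ and the orbits are oriented. Moreover $\pi_1(L)$ surjects onto $\pi_1(S)$, so $b_1(S)=0$ and $S$ is a sphere. The bundle $L\to S$ has Chern number $e\cdot[S]$, and the description of circle bundles over $S^2$ gives both the criterion and the diffeomorphism type. Formula \eqref{eq:level} follows from $0=\int_S\eta_h=(\kappa-he)\cdot[S]$.
\end{proof}

\begin{remark}
In a neck that is not skew, all the classes $[\eta_h]$ lie on one line through the origin, and $e$ lies on this line too. Every Lagrangian sphere then has $e\cdot[S]=0$. So only skew necks contain invariant rational homology spheres.
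\end{remark}

Our necks will be open subsets of singular projective threefolds. The next lemma moves them into smooth ones. It is the usual symplectic parallel transport, compare \cite{Rua01,HK15}. We give the proof because we need the embedding on the whole of a non-compact set.

\begin{lemma}\label{lem:transport}
Let $\Delta\subset\cc$ be a disc centred at $0$, let $\XX\subset\pp^N\times\Delta$ be a closed analytic subspace with fibres $X_t$, and let $W\subset X_0$ be open. Suppose that the morphism $\XX\to\Delta$ is smooth at all points of $W$ and at all points of the fibres $X_t$ with $t\neq0$. Give the fibres the Fubini--Study form. Then there is a smooth family of symplectic embeddings
\[
\Phi_t\colon W\longrightarrow X_t,\qquad t\in\Delta\cap\rr_{\geq0},
\]
where $\Phi_0$ is the inclusion. For $0<s<t$, the map $\Phi_t$ is the composition of $\Phi_s$ with a symplectomorphism $X_s\to X_t$.
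\end{lemma}

\begin{proof}
Let $Y$ be the part of $\XX\smallsetminus(X_0\smallsetminus W)$ lying over $\Delta\cap\rr$. It is a smooth manifold, and $t\colon Y\to\rr$ is a submersion. The pull-back $\omega$ of the Fubini--Study form to $Y$ is closed, and it is non-degenerate on the fibres of $t$. Its kernel is therefore a line field transverse to the fibres. Let $v$ be the vector field with $\iota_v\omega=0$ and $dt(v)=1$. By Cartan's formula, the local flow of $v$ preserves $\omega$.

The integral curve starting at a point $p\in W$ exists up to some time $\varepsilon>0$, which may depend on $p$. For every $t>\varepsilon$ in $\Delta$, the part of $Y$ over $[\varepsilon,t]$ is compact. Hence the curve extends up to time $t$, and we let $\Phi_t(p)$ be its endpoint. The time-$t$ map of a flow is a diffeomorphism from its domain onto its image, so $\Phi_t$ is a symplectic embedding. The flow for time $t-s$ gives the required symplectomorphism between the compact fibres $X_s$ and $X_t$.
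\end{proof}

The same flow can be used along any smooth path of smooth projective varieties in $\pp^N$. In particular, any two smooth complete intersections of the same multidegree are symplectomorphic, since their parameter space is connected.

\section{Preliminary results}

By Lemma~\ref{lem:invariant}, we have to find Lagrangian spheres with prescribed intersection numbers against $\kappa$ and $e$. We first find the homology classes, and then the spheres.

\begin{lemma}\label{lem:roots}
Let $M\subset\Lambda$ be a primitive sublattice of rank two, and let $\lambda\colon M\to\zz$ be a homomorphism. Let $R(\lambda)$ be the set of roots $\sigma$ with $\sigma\cdot v=\lambda(v)$ for all $v\in M$. Then $R(\lambda)$ is not empty, and the differences of its elements span $M^\perp\otimes\qq$.
\end{lemma}

\begin{proof}
Choose a basis of $M$, with Gram matrix $\left(\begin{smallmatrix}2b&c\\c&2d\end{smallmatrix}\right)$. Let $u_1,u_1'$ and $u_2,u_2'$ be the standard bases of two copies of $U$. The vectors
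\[
u_1+bu_1',\qquad cu_1'+u_2+du_2'
\]
have the same Gram matrix and generate a primitive sublattice of $U^{\oplus2}$. By (F1), there is thus an orthogonal decomposition $\Lambda=U\oplus\Lambda'$ such that $M\subset\Lambda'$ and the lattice $M'=M^\perp\cap\Lambda'$ contains a copy of $E_8(-1)$. Note that $M^\perp=U\oplus M'$.

Since $\Lambda'$ is unimodular and $M$ is primitive, there is a class $\tau\in\Lambda'$ with $\tau\cdot v=\lambda(v)$ for all $v\in M$. Let $u,u'$ be the standard basis of the summand $U$. For $w\in M'$ put
\[
\sigma_w=\tau+w+u-\Bigl(1+\frac{(\tau+w)^2}{2}\Bigr)u'.
\]
This class is integral because $\Lambda$ is even. It has square $-2$ and it differs from $\tau$ by an element of $M^\perp$. So $\sigma_w\in R(\lambda)$.

Let $D\subset M^\perp\otimes\qq$ be the span of the differences. We have
\[
\sigma_w+\sigma_{-w}-2\sigma_0=-(w^2)\,u'.
\]
Taking $w$ with $w^2\neq0$ shows that $u'\in D$. Exchanging the roles of $u$ and $u'$ gives $u\in D$. Finally $\sigma_w-\sigma_0$ is congruent to $w$ modulo $u'$, so $M'\subset D$.
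\end{proof}

The following statement is well known. We include a proof, since we apply it to K\"ahler forms that are not Ricci-flat and to surfaces that are not general.

\begin{lemma}\label{lem:sphere}
Let $\eta$ be a K\"ahler form on a K3 surface $Z$, and let $\sigma$ be a root with $\sigma\cdot[\eta]=0$. Then $\sigma$ is the class of an embedded sphere that is Lagrangian for $\eta$.
\end{lemma}

\begin{proof}
Write $k=[\eta]$, and let $T\subset\Lambda_\rr$ be the orthogonal complement of $k$ and $\sigma$. The period plane $P_0$ is orthogonal to $k$ and has dimension two. Hence it has a basis $p_0,q$ with $p_0\in T$.

Consider an integral class $\tau$ orthogonal to $k$. If $\tau$ is orthogonal to all of $T$, then it lies in the span of $k$ and $\sigma$. Since $k^2>0$, it is then a real multiple of $\sigma$, and since a root is indivisible, it lies in $\zz\sigma$. Every other such $\tau$ therefore defines a proper hyperplane of $T$. Choose $p\in T$ close to $p_0$ and outside these countably many hyperplanes. Then
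\begin{equation}\label{eq:pic}
\{\tau\in\Lambda\,:\,\tau\cdot k=\tau\cdot p=0\}=\zz\sigma.
\end{equation}

Let $P$ be the plane spanned by $p$ and $q$, and let $J_P$ be the complex structure given by (F2). The class $k$ has type $(1,1)$ for $J_P$. Extend $\eta$ to a family of K\"ahler forms as in (F3). The harmonic representative of $k$ depends continuously on the metric, and it equals $\eta$ at $P_0$. For $p$ close enough to $p_0$, it is thus a positive $(1,1)$-form for $J_P$. So $k$ is a K\"ahler class for $J_P$. We may also assume that $\eta$ tames $J_P$, which means that $\eta(v,J_Pv)>0$ for all non-zero tangent vectors $v$.

Let $\eta'$ be the Ricci-flat K\"ahler form for $J_P$ in the class $k$. All convex combinations of $\eta$ and $\eta'$ tame $J_P$, so they are symplectic. By Moser's theorem, it is enough to find a sphere in the class $\sigma$ that is Lagrangian for $\eta'$.

Scale the holomorphic two-form $\Omega$ of $J_P$ as in (F4), and choose its phase so that $[\im\Omega]$ is a multiple of $p$. Let $J'$ be the complex structure with holomorphic two-form $\im\Omega+i\eta'$. By \eqref{eq:pic}, its Picard group is $\zz\sigma$. A line bundle of class $\sigma$ has Euler characteristic $2+\sigma^2/2=1$. By Serre duality, one of $\pm\sigma$ is the class of an effective divisor $C$. The classes of the components of $C$ are integer multiples of $\sigma$, and these integers all have the same sign, because each component has positive area for the K\"ahler form $\re\Omega$. Hence $C$ is reduced and irreducible. It has arithmetic genus zero by adjunction, so it is a smooth rational curve.

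The holomorphic two-form of $J'$ vanishes on $C$, and so does its imaginary part $\eta'$. With a suitable orientation, $C$ is the required sphere.
\end{proof}

\section{The classification theorem}\label{sec:class}

We can now say exactly which levels of a skew neck contain an invariant rational homology sphere. For a primitive neck we also determine the manifolds that occur.

\begin{theorem}\label{thm:class}
Let $W$ be a skew neck over $Z\times I$, and let $h\in I$.
\begin{enumerate}[a)]
\item The level $W_h$ contains an invariant Lagrangian rational homology sphere if and only if $h$ is rational.
\item If $h=a/n$ in lowest terms, then every such Lagrangian is diffeomorphic to $L(m,1)$ for a positive multiple $m$ of $n$.
\item If $W$ is primitive, then every positive multiple of $n$ occurs. It occurs for a Lagrangian $L(S,h)$ with $\int_S\Omega_Z\neq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
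The numerator and the denominator in \eqref{eq:level} are integers. So Lemma~\ref{lem:invariant} gives part \emph{b)} and the necessity in part \emph{a)}.

Let $h=a/n$, and let $M=\Lambda\cap(\qq\kappa+\qq e)$. This is a primitive sublattice of rank two. For a positive integer $j$, define a linear form on $M\otimes\qq$ by
\[
\lambda_j(\kappa)=ja,\qquad\lambda_j(e)=jn.
\]
It takes integer values on $M$ for some $j$, and for every $j$ if $W$ is primitive. Fix such a $j$. By Lemma~\ref{lem:roots} there is a root $\sigma\in R(\lambda_j)$, and by \eqref{eq:DH} it satisfies
\[
\sigma\cdot[\eta_h]=ja-\frac{a}{n}\,jn=0.
\]
Lemma~\ref{lem:sphere} provides a Lagrangian sphere $S\subset(Z,\eta_h)$ in the class $\sigma$. Since $e\cdot\sigma=jn$, the Lagrangian $L(S,h)$ is diffeomorphic to $L(jn,1)$.

It remains to arrange that $\sigma\cdot[\Omega_Z]\neq0$. The classes $\kappa-h'e$ have type $(1,1)$ for all $h'\in I$, hence so do all classes in $M$. Thus $[\overline\Omega_Z]$ belongs to $M^\perp\otimes\cc$. As $[\Omega_Z]\cdot[\overline\Omega_Z]>0$, the class $[\Omega_Z]$ is not orthogonal to $M^\perp$. By the last assertion of Lemma~\ref{lem:roots}, it is not orthogonal to all elements of $R(\lambda_j)$.
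\end{proof}

We next construct the necks needed for Theorem~\ref{thm:main}. After linear equations are discarded, a Calabi--Yau complete intersection threefold is defined in $\pp^{r+3}$ by $r$ equations of degrees $d_i\geq2$ with $\sum d_i=r+4$. There are five possibilities. We split the coordinates as
\[
x=(x_0,\dotsc,x_{r+1}),\qquad y=(y_0,y_1),
\]
and take general forms $F_1,\dotsc,F_r$ that are bihomogeneous in $(x,y)$, with the bidegrees listed in Table~\ref{tab:deg}. In every row, $F_i$ has total degree $d_i$ and the bidegrees add up to $(r+2,2)$.

\begin{table}[ht]
\centering
\begin{tabular}{llll}
\toprule
Ambient space of $X$ & Degrees & Ambient space of $Z$ & Bidegrees\\
\midrule
$\pp^4$ & $5$ & $\pp^2\times\pp^1$ & $(3,2)$\\
$\pp^5$ & $2,4$ & $\pp^3\times\pp^1$ & $(1,1),(3,1)$\\
$\pp^5$ & $3,3$ & $\pp^3\times\pp^1$ & $(2,1),(2,1)$\\
$\pp^6$ & $2,2,3$ & $\pp^4\times\pp^1$ & $(1,1),(1,1),(3,0)$\\
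$\pp^7$ & $2,2,2,2$ & $\pp^5\times\pp^1$ & $(1,1),(1,1),(2,0),(2,0)$\\
\bottomrule
\end{tabular}
\medskip
\caption{Bihomogeneous degenerations of the five families.}\label{tab:deg}
\end{table}

These forms define two varieties:
\begin{align*}
Z&=\{F_1=\dots=F_r=0\}\subset\pp^{r+1}\times\pp^1,\\
W&=\{F_1=\dots=F_r=0,\ x\neq0,\ y\neq0\}\subset\pp^{r+3}.
\end{align*}

\begin{proposition}\label{prop:neck}
The variety $Z$ is a K3 surface. With the Fubini--Study form, $W$ is a primitive neck over $Z\times(0,1)$.
\end{proposition}

\begin{proof}
Let $Q=\pp^2$ if $r=1$. If $r\geq2$, let $Q\subset\pp^{r+1}$ be the threefold defined by $F_3,\dotsc,F_r$. By the theorems of Bertini and Lefschetz, $Q$ is smooth and simply connected, and its hyperplane class generates $H^2(Q,\zz)$. The surface $Z$ is a transverse intersection of one or two general very ample divisors in $Q\times\pp^1$. By the Lefschetz theorem again, $Z$ is simply connected and the map
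\[
H_2(Z,\zz)\longrightarrow H_2(Q\times\pp^1,\zz)\cong\zz^2
\]
is surjective. Dually, the hyperplane classes $\xi$ of $\pp^{r+1}$ and $\varphi$ of $\pp^1$ form a basis of a primitive sublattice of $H^2(Z,\zz)$. The canonical bundle of $Z$ is trivial by adjunction, so $Z$ is a K3 surface.

The map $\pi\colon W\to Z$ given by $[x:y]\mapsto([x],[y])$ is a principal $\cc^*$-bundle for the action that scales $x$. In particular, $W$ is cut out transversally by the $F_i$. A point $[x:y]$ can be read as the linear isomorphism $\cc y\to\cc x$ that sends $y$ to $x$. This identifies $W$ with the complement of the zero section in $\mathcal{O}_Z(-1,1)$.

Let $\theta\in S^1$ act by $[x:y]\mapsto[\exp(2\pi i\theta)x:y]$, and put
\[
\mu=\frac{|x|^2}{|x|^2+|y|^2}.
\]
Then $(\pi,\mu)\colon W\to Z\times(0,1)$ is a principal circle bundle with Chern class $e=\varphi-\xi$. On the unit sphere of $\cc^{r+4}$ we have $\mu=|x|^2$, and the Fubini--Study form $\omega$ pulls back to
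\[
\frac{i}{2\pi}\sum dx_j\wedge d\bar x_j+\frac{i}{2\pi}\sum dy_j\wedge d\bar y_j.
\]
Contracting with the generator of the action gives $\iota_V\omega=-d\mu$. Over the level $W_h$, the vectors $x$ and $y$ lie on spheres of squared radii $h$ and $1-h$. Hence $\omega$ restricts to $\pi^*\eta_h$ on $W_h$, where
\[
\eta_h=\bigl(h\,\omega_{\pp^{r+1}}+(1-h)\,\omega_{\pp^1}\bigr)\big|_Z.
\]
This is a K\"ahler form with class $h\xi+(1-h)\varphi=\varphi-he$. So \eqref{eq:DH} holds with $\kappa=\varphi$. The classes $\kappa$ and $e$ generate the same lattice as $\xi$ and $\varphi$, and the neck is primitive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G_1,\dotsc,G_r$ be equations of $X$, and let $F_1,\dotsc,F_r$ be as above. Define $X_t$ by the forms
\[
F_{i,t}=(1-t)F_i+tG_i,\qquad t\in\cc.
\]
Being a smooth complete intersection is a Zariski open condition, and it holds at $t=1$. It therefore holds for all $t\neq0$ in a small disc $\Delta$ around the origin. The Jacobian criterion shows that the family is also smooth along the open subset $W\subset X_0$. Lemma~\ref{lem:transport} gives symplectic embeddings $\Phi_t\colon W\to X_t$. Fix $t_0>0$ in $\Delta$. Since $X_{t_0}$ is symplectomorphic to $X$, it suffices to prove the theorem for $X_{t_0}$.

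Let $h=a/n\in(0,1)$ be in lowest terms. By Proposition~\ref{prop:neck} and Theorem~\ref{thm:class}\,\emph{c)}, the level $W_h$ contains a Lagrangian $K_h=L(S_h,h)$ that is diffeomorphic to $L(n,1)$ and satisfies $\int_{S_h}\Omega_Z\neq0$. Set $L_h=\Phi_{t_0}(K_h)$. The $K_h$ lie in different levels and $\Phi_{t_0}$ is injective, so the $L_h$ are pairwise disjoint.

We still have to show that $L_h$ is non-trivial in rational homology. Let $E$ be the Euler vector field of $\cc^{r+4}$. The Poincar\'e residue
\[
\Theta_t=\operatorname{Res}\frac{\iota_E(dx_0\wedge\dots\wedge dx_{r+1}\wedge dy_0\wedge dy_1)}{F_{1,t}\cdots F_{r,t}}
\]
is a nowhere vanishing holomorphic three-form on $X_t$ for $t\neq0$, and on $W$ for $t=0$. It depends holomorphically on $t$. When $x$ is scaled, the numerator and the product $F_1\cdots F_r$ both have weight $r+2$. Thus $\Theta_0$ is $\cc^*$-invariant, and $\iota_V\Theta_0$ is the pull-back of a nowhere vanishing holomorphic two-form on $Z$. In other words, $\iota_V\Theta_0=c\,\pi^*\Omega_Z$ for a constant $c\neq0$. Integration along the orbits gives
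\[
\int_{K_h}\Theta_0=\pm c\int_{S_h}\Omega_Z\neq0.
\]
As $K_h$ is compact, the integral of the closed form $\Theta_s$ over $\Phi_s(K_h)$ is non-zero for all sufficiently small $s>0$. For such an $s<t_0$, the class of $\Phi_s(K_h)$ in $H_3(X_s,\qq)$ is non-zero. By Lemma~\ref{lem:transport}, a diffeomorphism $X_s\to X_{t_0}$ carries $\Phi_s(K_h)$ to $L_h$. This finishes the proof.
\end{proof}

\begin{remark}
For the quintic we have $\xi^2=2$, $\xi\cdot\varphi=3$ and $\varphi^2=0$. Therefore
\[
\int_W\omega^3=3\int_0^1[\eta_h]^2\,dh=3\int_0^1(6h-4h^2)\,dh=5.
\]
This is the degree of the quintic, so the embedded neck has full measure.
\end{remark}

\section{Tyurin degenerations}\label{sec:tyurin}

The circle action in Proposition~\ref{prop:neck} came from a symmetry of the singular fibre. Here we use instead the local circle action that exists around every smooth divisor. It gives shorter necks, but it needs no algebraic symmetry.

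\begin{theorem}\label{thm:tyurin}
Let $\XX\subset\pp^N\times\Delta$ be a flat family of projective threefolds whose fibres $X_t$ are smooth for $t\neq0$. Suppose that $X_0$ is the reduced union of two smooth threefolds $Y_1$ and $Y_2$ whose intersection is a K3 surface $Z$. Suppose also that the hyperplane class and the first Chern class of the normal bundle of $Z$ in $Y_1$ are linearly independent in $H^2(Z,\qq)$. Then, for $t\neq0$, the threefold $X_t$ with its Fubini--Study form contains infinitely many pairwise disjoint Lagrangian lens spaces.
\end{theorem}

The total space $\XX$ is not required to be smooth. The neck is supplied by the following lemma.

\begin{lemma}\label{lem:tube}
Let $Z$ be a K3 surface in a smooth threefold $Y\subset\pp^N$, with normal bundle $\NN$. For some $\delta>0$, an open subset of $Y\smallsetminus Z$ is a neck over $Z\times(0,\delta)$ in which $\kappa$ is the hyperplane class and $e=c_1(\NN)$.
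\end{lemma}

\begin{proof}
Let $\eta$ be the Fubini--Study form of $Z$. Choose a Hermitian metric on the bundle $\pi\colon\NN\to Z$, and let $\mu$ be the squared norm. The Chern connection defines an angular one-form $\alpha$ on the complement of the zero section. It is invariant under $\cc^*$ and satisfies
\[
\alpha(V)=1,\qquad d\alpha=-\pi^*\rho,
\]
where $\rho$ is a real $(1,1)$-form representing $c_1(\NN)$. The form $\mu\alpha$ extends smoothly over the zero section. Put
\[
\omega'=\pi^*\eta+d(\mu\alpha).
\]
This form is closed, and it is non-degenerate near the zero section. It restricts to $\eta$ on the zero section, whose symplectic normal bundle is $\NN$. These are also the induced form and the symplectic normal bundle of $Z$ in $Y$. By the symplectic neighbourhood theorem \cite[Section 3.4]{MS17}, they determine a neighbourhood of $Z$ up to symplectomorphism. Hence, for small $\delta$, the set $\{0<\mu<\delta\}$ with the form $\omega'$ is symplectomorphic to an open subset of $Y\smallsetminus Z$.

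Cartan's formula gives $\iota_V\omega'=-d\mu$. On the level $\mu=h$, the form $\omega'$ restricts to $\pi^*(\eta-h\rho)$. After shrinking $\delta$, the form $\eta-h\rho$ is K\"ahler for all $h\in(0,\delta)$. So the three conditions of Definition~\ref{def:neck} hold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tyurin}]
Lemma~\ref{lem:tube} gives a skew neck $W\subset Y_1\smallsetminus Z$. It is open in the smooth locus of $X_0$, so by flatness the family is smooth along $W$. By Theorem~\ref{thm:class}, each rational level of $W$ contains a Lagrangian lens space. After a rotation of $\Delta$ we may assume that $t$ is real and positive. Lemma~\ref{lem:transport} then embeds $W$ symplectically into $X_t$.
\end{proof}

\begin{corollary}\label{cor:fano}
Let $P$ be a smooth projective fourfold with $-K_P=A+B$, where $A$ and $B$ are very ample. Let $H$ be an ample divisor whose class is not proportional to that of $B$. Then every smooth anticanonical divisor $X\subset P$, with any K\"ahler form in the class $H|_X$, contains infinitely many pairwise disjoint Lagrangian lens spaces.
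\end{corollary}

\begin{proof}
Embed $P$ by a multiple of $H$. By Moser's theorem and rescaling, we may assume that $X$ carries the Fubini--Study form. Take general divisors $Y_1\in|A|$ and $Y_2\in|B|$. By adjunction and the Lefschetz theorem, $Z=Y_1\cap Y_2$ is a K3 surface and $H^2(P,\qq)$ injects into $H^2(Z,\qq)$. The normal bundle of $Z$ in $Y_1$ is $B|_Z$, whose class is thus independent of $H|_Z$. Theorem~\ref{thm:tyurin} applies to a small disc around $Y_1+Y_2$ in the pencil spanned by $Y_1+Y_2$ and $X$. All smooth members of this pencil are symplectomorphic to $X$.
\end{proof}

For example, on $\pp^2\times\pp^2$ we can take $\{A,B\}=\{(1,2),(2,1)\}$, and on $\pp^1\times\pp^3$ we can take $\{A,B\}=\{(1,1),(1,3)\}$. No ample class is proportional to both summands. Hence the Calabi--Yau threefolds of bidegrees $(3,3)$ and $(2,4)$ satisfy the conclusion for every polarization.

\section{Final remarks}

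The Calabi--Yau condition is essential to the construction. A hypersurface in $\pp^4$ of another degree degenerates in the same way, and the reduced space is a surface $Z\subset\pp^2\times\pp^1$ of bidegree $(b,c)\neq(3,2)$. A Lagrangian sphere in $Z$ is orthogonal both to $[\eta_h]$ and to the canonical class $(b-3)\xi+(c-2)\varphi$. These two classes are independent for all but at most one value of $h$. At all other levels the sphere is orthogonal to $e$, and no lens space appears.

Doran, Harder and Thompson \cite{DHT17} predict that Tyurin degenerations are mirror to K3 fibrations. It is therefore plausible that our lens spaces correspond to rigid curves lying in special fibres of a K3 fibration on the mirror. This is only a heuristic, and we have not computed the corresponding objects of the Fukaya category. We also do not know whether the $L_h$ have special Lagrangian representatives for a Ricci-flat metric.

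By Theorem~\ref{thm:class}\,\emph{b)}, an invariant Lagrangian sphere must lie at an integer level, and the necks of Proposition~\ref{prop:neck} have no such level. A different idea is needed to decide whether Varchenko's bound on nodes has any symplectic counterpart.

\begin{question}
Does a smooth quintic threefold contain infinitely many pairwise disjoint Lagrangian spheres? Does it contain more than $135$?
\end{question}

\end{document}
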